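\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,array}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\OO}{\widetilde O}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\viol}{\operatorname{viol}}

\title{Almost-Optimal Quantum Time Bounds for Maximum Flow,\\
Minimum Cut and Bipartite Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a quantum algorithm that computes an exact maximum flow and a
minimum $s$--$t$ cut in \emph{time} $n^{1+o(1)}\sqrt{n+\nu}$, where $\nu$
is the flow value and capacities are polynomially bounded integers. The
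network may be directed and given by its adjacency matrix, or undirected
and given by unsorted adjacency arrays. For unit capacities the time is
$n^{3/2+o(1)}$. This matches the query lower bounds, whereas classical
algorithms need $\Omega(n^2)$ time. More generally, we solve minimum-cost
flow in time $n^{o(1)}(K+\sqrt{mK})$ whenever some optimum uses at most
$K\ge n$ arcs. Maximum bipartite matching, assignment, optimal transport
and vertex-capacitated flow therefore take time $n^{o(1)}(n+\sqrt{mn})$.
For weighted matching this is optimal at every density, up to the factor
$n^{o(1)}$. The algorithm runs an interior point method on a growing
subgraph and uses quantum search to find the arcs it is missing. Its main
component is a deterministic structure of local certificates, under which
the input arrays are searched only $n^{o(1)}$ times on average. Running
times assume classical memory that can be read in superposition.
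\end{abstract}

\section{Introduction}

Can a quantum computer solve a network flow problem exactly in less time
than it takes to read the network? Classically, maximum flow, minimum-cost
flow and bipartite matching take $m^{1+o(1)}$ time~\cite{CKL22}, and
$\Omega(m)$ queries are needed just to decide whether $s$ reaches
$t$~\cite{AAL24}. Quantum search brings spanning trees and shortest paths
down to $\OO(\sqrt{mn})$~\cite{DHHM06}. For flows and matchings, the
quantum algorithms of Ambainis--\v{S}palek~\cite{AS06} have been overtaken
by the classical ones, and the sharp quantum results count only queries.

Two such results are our starting point. Blikstad, van den Brand, Efron,
Mukhopadhyay and Nanongkai~\cite{BBEMN22} find a maximum bipartite matching
with $\OO(n^{3/2})$ queries. Lu, Ren and Liu~\cite{LRL26} prove that
minimum $s$--$t$ cut in simple undirected graphs has query complexity
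$\widetilde\Theta(n^{3/2})$. Their algorithm may take exponential time,
and they leave total time and weighted inputs open. It also does not
produce a flow; Apers--Auza--Lee~\cite{AAL24} asked whether a maximum flow
can be found with a sublinear number of queries. We attain the exponent
$3/2$ in total time for all of these problems, and also for directed flows
and weighted matchings. Table~\ref{tab:comparison} shows the dense case.

\begin{table}[htb]
\centering\small
\renewcommand{\arraystretch}{1.18}
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{0.33\linewidth}
>{\raggedright\arraybackslash}p{0.42\linewidth}
>{\raggedright\arraybackslash}p{0.17\linewidth}@{}}
\toprule
Problem & Earlier bounds & Time here\\
\midrule
Minimum $s$--$t$ cut, simple undirected graphs
& $\widetilde\Theta(n^{3/2})$ queries~\cite{LRL26};
$n^{7/4+o(1)}$ time reported in~\cite{Senge26} & $n^{3/2+o(1)}$\\
Maximum flow, unit capacities, undirected or directed
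& $n^{2+o(1)}$ classical time~\cite{CKL22} & $n^{3/2+o(1)}$\\
Maximum bipartite matching
& $\widetilde\Theta(n^{3/2})$ queries~\cite{BBEMN22,Zhang04};
$n^{2+o(1)}$ classical time & $n^{3/2+o(1)}$\\
Assignment, optimal transport
& $n^{2+o(1)}$ classical time & $n^{3/2+o(1)}$\\
\bottomrule
\end{tabular}
\caption{Worst-case bounds for exact solutions on dense graphs. Every
row has an $\Omega(n^{3/2})$ quantum query lower bound. The directed
bound uses adjacency-matrix access.}
\label{tab:comparison}
\end{table}

\subsection{Our results}

Costs, capacities and demands are integers of absolute value $n^{O(1)}$.
All algorithms succeed with high probability and output a flow as the list
of its nonzero entries.

\begin{theorem}[Maximum flow]\label{thm:flow}
Let a network have $n$ vertices and maximum $s$--$t$ flow value $\nu$,
which need not be known. A maximum flow and a minimum $s$--$t$ cut can be
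computed in quantum time
\begin{enumerate}
\item[(i)] $n^{1+o(1)}\sqrt{n+\nu}$, for a directed or undirected network
given by its adjacency matrix;
\item[(ii)] $n^{o(1)}\bigl(n+\sqrt{mn}+n\sqrt\nu\bigr)$, for an undirected
network with $m$ edges and no parallel edges, given by adjacency arrays in
arbitrary order.
\end{enumerate}
For unit capacities both bounds are at most $n^{3/2+o(1)}$.
\end{theorem}

\begin{theorem}[Minimum-cost flow and matching]\label{thm:mcf}
Let a feasible minimum-cost flow instance with $n$ vertices and $m$ arcs
be given by adjacency arrays, together with a number $K\ge n$ such that
some optimal flow uses at most $K$ arcs. An optimal flow and optimal dual
potentials can be computed in quantum time $n^{o(1)}(K+\sqrt{mK})$.

In particular, time $n^{o(1)}(n+\sqrt{mn})$ suffices for
maximum-cardinality and maximum-weight bipartite matching, for
uncapacitated minimum-cost flow with a finite optimum (including
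assignment and optimal transport), and for maximum flow and minimum
$s$--$t$ cut with vertex capacities. With matrix access these take time
$n^{3/2+o(1)}$.
\end{theorem}

Section~\ref{sec:lower} shows that the factor $n^{o(1)}$ is the only
possible loss in Theorem~\ref{thm:flow}(i) for $n\le\nu\le n^2/16$, in
both parts of that theorem for dense unit-capacity graphs, and for
weighted matching at every density.

\paragraph{Scope.}
We use the memory model of Apers--de Wolf~\cite{AdW22} and
Apers--Lee~\cite{AL21}. The query bounds implied by our theorems do not
depend on it. We do not claim that part~(ii) is tight on sparse graphs,
and we do not treat nonbipartite matching. Multicut with three demands is
NP-hard~\cite{DJPSY94}, so the general multicut bound of~\cite{LRL26} is
not expected to have a time-efficient version.

\subsection{The three ingredients of the upper bound}

We keep an explicit subgraph $H$, optimize on it, and search the input for
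an arc that ought to be added. Searching all $m$ arcs after each of $n$
additions would cost $n\sqrt m$. One left-to-right pass that stops $n$
times costs only $\OO(\sqrt{mn})$. The difficulty is that each addition
changes the dual solution, so an arc that was passed over may become
relevant.

\paragraph{Estimates that rarely expire (Lemma~\ref{lem:est}).}
Certain arcs of $H$, called probes, determine the dual potential
difference between their ends up to a known error. Short paths of probes
then give estimates for other pairs, and an estimate can certify that an
arc is not needed. We search the array of a vertex again only when one of
its estimates expires. A single clustering of the probes would not work,
because one probe could repeatedly join and separate two large clusters.
Instead we cluster the recently inserted probes at several time scales,
and rebuild a clustering only when enough events have occurred to pay for
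it. A probe is inserted only on a pair that has no estimate. An entropy
argument shows that this rule keeps the number of live probes small, even
against an adversary.

\paragraph{A barrier that pays for probes (Lemma~\ref{lem:phase}).}
Each probe contributes a shifted logarithmic barrier that vanishes at zero
flow. It can be inserted for free, and removed almost for free when its
flow returns to near zero. The range of the objective is governed by the
number of \emph{live} probes, while the number of events is governed by
the decrease of the objective. Lemma~\ref{lem:est} bounds the first
quantity by a tiny fraction of the second, plus a term almost linear in
$K$. Hence there are only $Kn^{o(1)}$ events.

\paragraph{Vertex orders from sampled duals (Lemmas~\ref{lem:order}
and~\ref{lem:dual}).}
A unit-capacity maximum flow can use $n^{3/2}$ arcs, so
Theorem~\ref{thm:mcf} alone gives only the exponent $7/4$. We construct a
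short list of vertex orders in which a large flow mostly uses arcs between
nearby vertices. There are few such pairs to search. Each order comes from
the dual of a randomly reweighted network that has a sparse optimum. For
undirected arrays, vertex degrees play the role of these orders.

\subsection{Lower bounds and related work}

The $\Omega(n^{3/2})$ lower bounds for undirected cut and for bipartite
matching are from~\cite{LRL26} and~\cite{Zhang04}. The other two lower
bounds we state are direct uses of the adversary method~\cite{Amb02}.

Selecting arcs by a cutting-plane method is the approach
of~\cite{BBEMN22}, and amortized search for the first marked item is
analyzed in~\cite{LL16}. Adding and dropping barrier terms is inspired by
Atkinson--Vaidya~\cite{AV95}. Our descent steps are those of the $\ell_1$
interior point method~\cite{CKL22} in its incremental
form~\cite{BLS23,CKL24}. We use the cycle solver of~\cite{CKL24} and
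Chuzhoy's neighborhood covers~\cite{Chu21} as black boxes. The insertion
rule resembles greedy spanners~\cite{ADDJS93}, especially those tolerating
bounded-degree faults~\cite{BHP24}, and the entropy potential comes from
the cut-matching game~\cite{KKOV07}. Arc lengths defined by a vertex order
appear in~\cite{BBST24}. The sparsity of acyclic flows is used
in~\cite{KL98,RSW18}, and our sampling of dual constraints is in the
spirit of~\cite{Cla95}.

Other quantum speedups cover approximate undirected cuts~\cite{AdW22},
global minimum cut~\cite{AL21}, negative-weight shortest
paths~\cite{ABC24}, and tall linear programs~\cite{AG23}. Weighted
matching in general graphs has an $\OO(nm^{2/3})$ time
algorithm~\cite{MIG26}. The report~\cite[Section 10.12.4]{Senge26} lists
the cut bound in Table~\ref{tab:comparison}, and a flow algorithm for
simple undirected graphs that is subquadratic when
$\nu\le n^{1-\Omega(1)}$. To our knowledge, no subquadratic worst-case
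quantum time bound was known for exact maximum flow or bipartite matching.

Section~\ref{sec:model} states the model and the cited tools.
Section~\ref{sec:est} builds the estimates, and Section~\ref{sec:mcf} uses
them to prove Theorem~\ref{thm:mcf}. Section~\ref{sec:flow} proves
Theorem~\ref{thm:flow}. Lower bounds and open questions follow.

\section{Model and preliminaries}\label{sec:model}

Let $V=[n]$, where $n$ is sufficiently large. Write $x_+=\max\{x,0\}$ and
$x_-=(-x)_+$. An arc $e=(u,v)$ has a cost $c_e$ and a capacity $w_e\ge1$.
There are $n^{O(1)}$ arcs, with parallel arcs allowed and no loops.
Minimum-cost flow minimizes $c^\top f$ over flows $0\le f\le w$ that meet
given vertex demands $b$. A \emph{potential} is a vector
$y\in\mathbb R^V$, and $r_e(y)=c_e+y_u-y_v$ is the reduced cost of $e$. If
$f$ and $f'$ meet the same demands, then
\begin{equation}\label{eq:reduced}
 c^\top f-c^\top f'=\sum_e r_e(y)(f_e-f'_e).
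\end{equation}
Distances in the residual network of an optimal flow, measured from a new
root joined to every vertex at cost zero, form an optimal dual potential.

\paragraph{Oracles and time.}
A matrix query returns the data of an ordered pair. In the array model,
each vertex has an array of known length and arbitrary order. A slot is
blank or gives the name, ends, cost and capacity of an incident arc. Every
arc occurs in the arrays of \emph{both} ends. For undirected graphs this
is the usual model, after $n$ degree queries.

Time counts gates, queries, classical RAM operations, and reads in
superposition of classical memory (QRAM). We describe the algorithm in
exact arithmetic. As in~\cite{CKL22,CKL24}, fixed-point numbers of
polylogarithmic length suffice: all our lengths and tolerances lie between
$n^{-O(1)}$ and $n^{O(1)}$, and the analysis has constant-factor slack.

\paragraph{Search and random strings.}
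Grover search with doubling and bisection moves a pointer past the next
marked slot of an array, or to its end, using $\OO(\sqrt g)$ predicate
evaluations if it moves by $g$ slots. The error can be made
inverse-polynomial, and we condition on all searches being correct. By
Cauchy--Schwarz, $S$ searches passing $N$ slots in total use
$\OO(S+\sqrt{SN})$ evaluations. In particular, the set reachable from a
vertex can be found in time $\OO(n+\sqrt{mn})$.

A time-$T$ quantum algorithm that queries a long uniformly random string
can be simulated without the string in time $\OO(T)$, with the same output
distribution~\cite{AdW22}; see also~\cite[Lemma 3.12]{AG23}.

\paragraph{Classical tools.}
An integral optimum of an explicit instance with $m$ arcs can be found in
time $(n+m)n^{o(1)}$~\cite{CKL22,CKL24}. We also use two deterministic
data structures, always on graphs of size $n^{O(1)}$.

\begin{fact}[Cycle solver~\cite{CKL24}]\label{fact:cycle}
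There is $\kappa_0=n^{-o(1)}$ such that the following holds for
$\kappa\le\kappa_0$ and $\varepsilon\le1$ with
$\kappa\varepsilon=n^{-o(1)}$, and for $z>0$. One can maintain a real flow
$f$ on a graph with lengths $\ell_e>0$ and gradients $g_e$, where
$\ell_e,1/\ell_e,|g_e|\le n^{O(1)}$, under three operations.
\begin{itemize}
\item Insert an arc with flow zero.
\item Update an arc: read $f_e$ and set $\ell_e,g_e$.
\item Step. Either certify that
$g^\top\chi\ge-\varepsilon\sum_e\ell_e|\chi_e|$ for every circulation
$\chi$, or add to $f$ a circulation $\chi$ with
$g^\top\chi=-\kappa\varepsilon z$ and $\sum_e\ell_e|\chi_e|\le z$. In the
latter case, report a set of arcs containing each arc whose flow has
changed by more than $z/\ell_e$ since it was last inserted, updated or
reported.
\end{itemize}
The total time and the total number of reports are at most $n^{o(1)}$
times the sum of the initial size and the number of operations.
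\end{fact}

This is the solver of~\cite[Definition 3.7]{CKL24}, with step size
$\kappa\varepsilon z$ and accuracy $z$; see
also~\cite[Section 5]{KMPS26}. Its underlying minimum-ratio cycle
structure is fully dynamic and its flow is stored in dynamic trees, so any
arc can be read and updated.

\begin{fact}[Neighborhood covers~{\cite[Theorem 1.2]{Chu21}}]
\label{fact:cover}
For $h_0=O(\log n)$ there are $h,\gamma=n^{o(1)}$ with the following
property. For an unweighted multigraph $Q$ undergoing edge deletions, one
can explicitly maintain a family of vertex sets, called clusters, such that
every ball of radius $h_0$ lies in a cluster. Given two vertices of a
cluster, a path of at most $h$ edges between them in the current $Q$ is
returned in time $O(h)$. New clusters may be created, an existing cluster
only loses vertices, and each vertex ever belongs to at most $\gamma$
clusters. The total update time is $n^{o(1)}$ times the initial size of $Q$.
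\end{fact}

For $q$ edges, this follows by setting the precision parameter of the
cited theorem to $1/\sqrt{\log\log q}$. Graphs of bounded size are handled
by taking connected components.

\section{Estimates of potential differences}\label{sec:est}

This section does not involve flows. Fix positive integer vertex weights
$\omega_v$, write $\omega(Z)=\sum_{v\in Z}\omega_v$, and fix $\beta>0$. A
\emph{probe} $e$ is an ordered pair $(u,v)$ of distinct vertices with a
real \emph{reading} $\rho_e$. An \emph{event} inserts a probe,
\emph{moves} a probe by changing its reading, or \emph{retires} a probe. A
probe is \emph{live} from insertion to retirement. A potential $y$ is
\emph{consistent} if $|y_v-y_u-\rho_e|\le\beta$ for all live probes.

There are at most $n^{O(1)}$ events. They arrive in batches, and only the
first event of a batch may be an insertion. We assume that a consistent
potential exists after every batch. Between batches, the structure
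implicitly holds \emph{estimates} of $y_v-y_u$ for some pairs $u,v$. Such
pairs are \emph{covered}.

\begin{lemma}\label{lem:est}
There is $h=n^{o(1)}$ such that, for every $1\le D\le n^{o(1)}$, there are
$R=n^{o(1)}$ and a deterministic structure with the following properties
after any $T$ events that end with a complete batch.
\begin{enumerate}
\item[(a)] A read-only query of worst-case time $n^{o(1)}$ decides whether
a pair is covered and, if so, returns an estimate. Every estimate held is
within $11h\beta$ of $y_v-y_u$ for every currently consistent $y$.
\item[(b)] After each batch the structure \emph{flags} some vertices. An
estimate for $u,v$ is held unchanged until $u$ or $v$ is flagged. The total
weight of flags, counted with multiplicity, and the total update time are
at most $Tn^{o(1)}$.
\item[(c)] If every probe is inserted on an uncovered pair, then at most
$R\,\omega(V)+T/D$ probes are live.
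\end{enumerate}
\end{lemma}

It is essential that $h$ does not depend on $D$, because
Section~\ref{sec:mcf} takes $D$ much larger than $h$.

\subsection{Blocks, clusters and guests}

Put $\tau=1/(100\ln n)$ and $h_0=\lceil200/\tau\rceil$, and take
$h,\gamma$ from Fact~\ref{fact:cover}. For a large absolute constant
$c_0$, set
\[
 D_0=\lceil c_0D\ln^2n\rceil,\qquad
 L=\left\lceil\sqrt{\ln n/\ln D_0}\right\rceil .
\]
Let $k$ be the least integer for which $k^L$ exceeds the bound on the
number of events. Since $D_0=n^{o(1)}$, both $k$ and $D_0^L$ are $n^{o(1)}$.

For $0\le i\le L$, cut the event sequence into \emph{level-$i$ blocks} of
$k^i$ consecutive events. The \emph{sub-blocks} of a level-$i$ block are
the level-$(i-1)$ blocks in it. Each level $1\le i\le L$ runs the following
construction separately, updating it at the end of every batch. Let $W$
and $W'$ be the block and sub-block that contain the next event.

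\paragraph{Clusters.}
Let $Q$ be the undirected graph of live probes that were inserted in $W$
before $W'$ and have had no event in $W'$. While $W'$ is current, $Q$ only
loses edges. Maintain the clusters of Fact~\ref{fact:cover} on $Q$, and
also regard every singleton of $V$ as an implicit cluster. When a cluster
$C$ is first present at the end of a batch, choose $v_0\in C$. For each
$v\in C$, let $\pi_C(v)$ be the signed sum of the readings on a path of at
most $h$ edges from $v_0$ to $v$. These labels never change. A vertex $v$
is \emph{active} once $\omega_v$ probes at $v$ have been inserted in $W$.

\paragraph{Guests.}
Suppose that $\omega_u$ live probes inserted in $W'$ join $u$ to vertices
of $C$. If $u$ is not already a \emph{guest} of $C$, make it one, and call
these $\omega_u$ probes its \emph{bundle}. Its guest label is the label of
the other end of one bundle probe, plus the signed reading of that probe.
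A bundle probe is \emph{intact} if it has had no event since the bundle
was formed and its other end is still in $C$. When no bundle probe is
intact, the guest label is withdrawn. A new one is issued immediately if
the condition holds again. A vertex may have both an ordinary label and a
guest label in $C$.

\paragraph{Estimates and flags.}
If $v$ is an active member of $C$, and $u$ is an active member or a guest
of $C$, the difference of their labels is an estimate for the pair. Flag
an active vertex when it leaves a cluster, and a guest when its label is
withdrawn. When $W'$ changes, flag all previously active vertices and all
guests, and rebuild the level.

\subsection{Accuracy and cost}

\begin{proof}[Proof of Lemma~\ref{lem:est}(a) and (b)]
A query inspects the at most $\gamma+1$ clusters of each of the two
vertices at each level, using balanced search trees.

Let $y^0$ be consistent when the labels of $C$ are computed, and let $y$
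be consistent now. For current members $v,v'$ of $C$, the label difference
is within $2h\beta$ of $y^0_v-y^0_{v'}$. These vertices are joined by a
path of at most $h$ edges in the current $Q$. Its probes were live, with
the same readings, when the labels were computed. Thus $y^0_v-y^0_{v'}$ is
within $2h\beta$ of $y_v-y_{v'}$, and the error for two members is at most
$4h\beta$.

When $u$ becomes a guest, its label difference with any member has error
at most $(4h+1)\beta$ for a potential consistent at that time. Later, let
$v'$ be the other end of an intact bundle probe. The potential difference
between $u$ and $v'$ has changed by at most $2\beta$. Passing from $v'$ to
any other member adds $4h\beta$. The total is at most $11h\beta$, which
proves (a).

An estimate disappears only when one of its two labels does, and the owner
of that label is then flagged. It remains to bound the cost at level $i$.
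If $T<k^{i-1}$, then $Q$ is empty and only guests are flagged. Otherwise
at most $2T/k^{i-1}$ sub-blocks have been current. In each of them, $Q$
has at most $k^i$ edges, the active vertices have weight at most $2k^i$,
and each is flagged at most $\gamma+1$ times as a member. The resulting
time and flag weight are at most $Tk\,n^{o(1)}$.

For guests, keep a list of the relevant probes for each pair $(u,C)$ that
has any. A probe ever lies in at most $2(\gamma+1)$ lists. Charge a guest
label, which costs $\omega_u$, to the $\omega_u$ probes of its bundle. For
a fixed list, a probe is charged at most once for each of its events, once
when its other end leaves $C$, and once for the last label of the
sub-block. These charges total $O(\gamma T)$. Sum over the $L$ levels.
\end{proof}

\subsection{The number of live probes}

Fix the first $T$ events. A \emph{survivor} is a probe that is live after
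them, and $|W|$ denotes the number of these events in a block $W$. Assume
that all insertions were on uncovered pairs. The next lemma says that most
survivors of a sub-block lie inside a light set of vertices.

\begin{lemma}\label{lem:block}
Let $W$ be a block of level at least one, let $Z\subseteq V$, and let
$d\ge2$. Its sub-blocks $W'$ can be assigned sets $Z_{W'}\subseteq Z$ with
$\omega(Z_{W'})\le400|W'|/d$ so that the following holds. Of the survivors
inserted in $W$ with both ends in $Z$, all but
\[
 26\,d\,\omega(Z)\ln n+816|W|/d
\]
have both ends in the set assigned to the sub-block of their insertion.
\end{lemma}

\begin{proof}
Consider only survivors inserted in $W$ with both ends in $Z$. Discard
those with an end that was inactive, at the level of $W$, just before the
insertion. At most $\omega(Z)$ are discarded. We \emph{process} some of
the rest in order of insertion.

\emph{Random walks.}
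Keep for each $v\in Z$ a distribution $P_v$ on walks starting at $v$.
Initially it is concentrated on the empty walk. Let $p_v$ be the
distribution of the last vertex. To process a probe $e$ with ends $u,v$,
replace $P_u$ by the following mixture, where $t_u=1/(d\omega_u)$:
\begin{itemize}
\item with probability $1-t_u$, draw from $P_u$;
\item with probability $t_u(1-\tau)$, cross $e$ and continue with a walk
drawn from $P_v$;
\item with probability $t_u\tau$, take the empty walk.
\end{itemize}
Simultaneously update $P_v$ by the symmetric rule. By induction, the
expected length under every $P_v$ is at most $1/\tau$, because
$(1-\tau)(1+1/\tau)\le1/\tau$. Also, every probe $e'$ satisfies
\begin{equation}\label{eq:congestion}
 \sum_{v\in Z}\omega_v\Pr\nolimits_{P_v}[\text{the walk uses }e']\le2/d.
\end{equation}
Indeed, processing $e'$ raises this sum from zero to at most $2/d$.
Processing another probe cannot raise it, since $\omega_ut_u=\omega_vt_v$.

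\emph{The sets $Z_{W'}$.}
At the start of a sub-block $W'$, let $F$ be the set of probes that have
an event in $W'$. Call $v\in Z$ \emph{bad} if a walk from $P_v$ meets $F$
with probability greater than $1/100$, or if more than $d\omega_v/100$
probes at $v$ are inserted in $W'$. Otherwise call it \emph{good}. Let
$Z_{W'}$ be the set of bad vertices. By~\eqref{eq:congestion} and by
counting ends of probes, each condition contributes weight at most
$200|W'|/d$. In $W'$ we process exactly the remaining survivors that have
a good end. Our task is to bound the number of processed probes.

Let $Q^\circ$ consist of the probes processed before $W'$ that are not in
$F$. It is a subgraph of $Q$ at every insertion in $W'$. Let $B(v)$ be the
ball of radius $100/\tau$ around $v$ in $Q^\circ$. For good $v$, Markov's
inequality gives $p_v(B(v))\ge0.98$ at the start of $W'$. The few updates
at $v$ leave
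\begin{equation}\label{eq:ball}
 p_v(B(v))\ge0.97\qquad\text{throughout }W'.
\end{equation}

\emph{Most processed probes join distant distributions.}
Suppose both ends $u,v$ of a processed probe are good. If $B(u)$ and
$B(v)$ met, then $u,v$ would be active members of a common cluster, and
the pair would be covered. So the balls are disjoint, and the total
variation distance between $p_u$ and $p_v$ exceeds $1/5$.

Now let $u$ be bad and $v$ good. Call the probe \emph{weak} if
$p_u(B(v))>3/4$ just before it is processed. If it is not weak, the
distance again exceeds $1/5$ by~\eqref{eq:ball}. Cut the processed probes
at $u$ in $W'$ into consecutive runs of length $\lceil d\omega_u/8\rceil$,
with the last possibly shorter. Before any probe of a run, $p_u$ is within
distance $1/8$ of its value at the start of the run. Hence the balls $B(v)$
of the weak probes in a run all have mass greater than $5/8$ under one
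distribution, and they pairwise intersect.

If a run had $\omega_u+1$ weak probes, all their good ends would be within
distance $h_0$ of the last one. Just before the last insertion, they would
lie in one cluster, and the first $\omega_u$ probes would have made $u$ its
guest. The last pair would then be covered. So each run has at most
$\omega_u$ weak probes. Summing over runs and bad vertices, $W'$ has at
most
\[
 \omega(Z_{W'})+8|W'|/d\le408|W'|/d
\]
weak probes.

\emph{Entropy.}
Let $\mathsf H$ be Shannon entropy in nats. The quantity
$\sum_{v\in Z}\omega_v\mathsf H(p_v)$ starts at zero and is at most
$\omega(Z)\ln n$. Put $\bar p=(p_u+p_v)/2$. Processing a probe replaces
$p_u$ by
\[
 (1-2t_u)p_u+2t_u(1-\tau)\bar p+t_u\tau(p_u+\mathbf1_u).
\]
By concavity and nonnegativity of entropy, the quantity increases by at
least
\[
 \frac4d\left(\mathsf H(\bar p)
 -\frac{\mathsf H(p_u)+\mathsf H(p_v)}2-\tau\ln n\right).
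\]
Pinsker's inequality bounds the entropy difference here from below by half
the squared total variation distance. Thus a weak probe contributes at
least $-1/(25d)$, and any other processed probe at least $1/(25d)$. The
number of processed probes is therefore at most $25d\,\omega(Z)\ln n$ plus
twice the number of weak probes. Adding the discarded probes proves the
lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:est}(c)]
Assign $V$ to the single level-$L$ block. Apply Lemma~\ref{lem:block}
recursively, with $d=D_0^i$ at level $i$. For $i<L$, the sets assigned to
level-$i$ blocks have total weight at most $400T/D_0^{i+1}$. The exceptions
at level $L$ number at most $26D_0^L\omega(V)\ln n+816T/D_0$, and those at
each lower level number $O(T\ln n/D_0)$. A survivor that is never an
exception has a nonempty set assigned to its own level-zero block. There
are at most $400T/D_0$ of these. Since $L\le\ln n$, the claim follows with
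$R=26D_0^L\ln n$ when $c_0$ is large enough.
\end{proof}

\section{Minimum-cost flow with a sparse optimum}\label{sec:mcf}

The application to maximum flow needs several classes of arcs with
different budgets. The \emph{load} of a flow on a set of arcs is the sum
of $f_e/w_e$ over that set. It is at most the number of arcs of the set
that the flow uses.

\begin{theorem}\label{thm:classes}
Partition the arcs of a feasible instance into $O(\log n)$ classes. Let
class $j$ be given by its own arrays, of total length $m_j\le n^{O(1)}$,
and let $n\le K_j\le n^{O(1)}$ be given. Suppose some optimal flow $f^*$
has load at most $K_j$ on each class $j$. Then an integral optimal flow,
and the optimal potential given by its residual distances, can be computed
with high probability in quantum time
\[
 n^{o(1)}\sum_j\Bigl(K_j+\sqrt{m_jK_j}\Bigr).
\]
\end{theorem}

\subsection{Phases and barriers}

Join vertex $1$ to every other vertex, in both directions, by artificial
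arcs of capacity $\|b\|_1+1$ and cost $n\|c\|_\infty+1$. Any simple
residual cycle of $f^*$ through such an arc has positive cost, so no
optimal flow uses one. Put these arcs in class $1$. They form the initial
explicit subgraph $H$, which is feasible and only grows. Write $\OPT$ for
the true optimum and $\OPT(H,c')$ for the optimum on $H$ with costs $c'$.

Let $A=\lceil\max\{\log^2n,\,1/\kappa_0,\,2000h\}\rceil=n^{o(1)}$, and let
$R\ge1$ be given by Lemma~\ref{lem:est} for $D=A^7$. Every quantity that is
$O(\log n)$ is at most $A$. The algorithm works in phases with
$\Delta=\Delta_0,\Delta_0/2,\ldots,1$, where $\Delta_0=n^{O(1)}$ is a
sufficiently large power of two. In a phase, set
\[
 M_j=\frac{\Delta}{A^2K_j},\qquad
 \mu_j=\frac{M_j}{A^5R},\qquad
 \mu'_j=\frac{\mu_j}{A^8},\qquad
 z=\frac{\min_j\mu'_j}{8A^2}.
\]
In formulas about an arc, $j$ denotes its class. The \emph{toll}
$\theta_e$ is the power of two in $(M_j/(2w_e),\,M_j/w_e]$. The load
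assumption gives
\begin{equation}\label{eq:toll}
 \theta^\top f^*\le\sum_jM_jK_j\le\Delta/A.
\end{equation}
Each phase starts with the invariant
\begin{equation}\label{eq:invariant}
 \OPT(H,c+\theta)\le\OPT+\Delta.
\end{equation}
It holds initially, since a feasible flow on the artificial arcs has
polynomial cost and total toll at most $2nM_1\le\Delta/2$.

We allow flows that meet the demands but violate their bounds. Let
$\viol_e(f)$ be the distance from $f_e$ to $[0,w_e]$, and let $\viol(f)$
be the sum over arcs. Put $\Gamma=8n(\|c\|_\infty+\Delta_0)$, where $c$ now
includes the artificial arcs. If $c\le c'\le c+\theta$, an optimal
potential for $(H,c')$ given by distances has reduced costs at most
$\Gamma/8$ in absolute value. Equation~\eqref{eq:reduced} and complementary
slackness give, for every $f$ on $H$ that meets the demands,
\begin{equation}\label{eq:penalty}
 \OPT(H,c')\le c'^\top f+\tfrac{\Gamma}{8}\viol(f).
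\end{equation}

For a \emph{weight} $\alpha>0$ and a maximum slope $\sigma>0$, define
\[
 \phi_{\alpha,\sigma}(x)=\frac{\sigma}{1+\sigma x_+/\alpha},\qquad
 \psi_{\alpha,\sigma}(x)=\sigma x_--\alpha\ln(1+\sigma x_+/\alpha).
\]
Then $\psi'=-\phi$ and $\psi(0)=0$. Moreover,
\begin{equation}\label{eq:phi}
 \left|\frac1{\phi(x)}-\frac1{\phi(x')}\right|\le\frac{|x-x'|}{\alpha},
 \qquad
 \phi(x)(x-x^*)\le\alpha-\sigma x_-\quad\text{for }x^*\ge0.
\end{equation}
An arc added to $H$ during the phase may receive one probe. The probe has
a \emph{scale} $\sigma_e\ge\theta_e$, which is a power of two. We decrease
the function
\[
 \Phi=\sum_{e\in H}\Bigl[(c_e+\theta_e)f_e+\psi_{\mu'_j,\Gamma}(f_e)
 +\psi_{\mu'_j,\Gamma}(w_e-f_e)\Bigr]
 +\sum_{e\text{ with a live probe}}\psi_{\mu_j,\sigma_e}(f_e).
\]
Let $\mathcal W$ be the total weight of all the $\psi$ terms in $\Phi$.

\subsection{One phase}

Maintain $f$ using Fact~\ref{fact:cycle} with $\kappa=\varepsilon=1/A$. To
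\emph{refresh} an arc, record $\bar f_e=f_e$ and compute the slopes
\[
 a_e=\phi_{\mu'_j,\Gamma}(\bar f_e),\qquad
 a'_e=\phi_{\mu'_j,\Gamma}(w_e-\bar f_e),\qquad
 p_e=\phi_{\mu_j,\sigma_e}(\bar f_e),
\]
with $p_e=0$ if $e$ has no live probe. Then set
\[
 g_e=c_e+\theta_e-a_e+a'_e-p_e,\qquad \ell_e=\theta_e+a_e+a'_e+p_e.
\]
An arc is refreshed when it enters the solver, when it is reported, and
when its probe retires.

Call the state \emph{stationary} when the solver returns its certificate.
The costs $g_e+\ell_e/A$ on arcs and $-g_e+\ell_e/A$ on their reversals
then have no negative cycle. Hence some potential $y$ satisfies
\begin{equation}\label{eq:stationary}
 r_e(y)=-\theta_e+a_e-a'_e+p_e+\zeta_e\ell_e,\qquad |\zeta_e|\le1/A,
 \qquad\text{for all }e\in H.
\end{equation}
This potential is used only in the analysis.

\paragraph{Events.}
A live probe stores the value $\hat p_e$ that $p_e$ had at its insertion or
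last move. Its reading is $\rho_e=c_e+\theta_e-\hat p_e$. It moves whenever
a refresh makes $|p_e-\hat p_e|>\sigma_e/A$. An arc added in this phase
\emph{fills} the first time that $\bar f_e\ge w_e/2$. A probe is
\emph{spent} if its arc has filled or if
$\bar f_e\le\mu_j/(A^6\sigma_e)$. To \emph{settle}, take steps until the
state is stationary. If some live probes are then spent, retire all of them
and repeat.

\paragraph{The test.}
The scales are the $O(\log n)$ powers of two from a lower bound on all
tolls up to the first one, $\sigma_{\max}$, that is at least $200\Gamma$.
For each class $j$ and scale $\sigma<\sigma_{\max}$, keep a structure from
Lemma~\ref{lem:est} for the probes of that class and scale. Use
\[
 \beta=6\sigma/A,\qquad \omega_v=1+\lfloor d_j(v)K_j/m_j\rfloor,
\]
where $d_j(v)$ is the length of the class-$j$ array of $v$ (we may assume
$m_j\ge1$). Thus $\omega(V)\le2K_j$. At scale $\sigma_{\max}$, every pair
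permanently has the estimate zero.

For $e=(u,v)\notin H$, let $\sigma(e)$ be the smallest scale at which $u,v$
is covered in the class of $e$. Let $\hat r_e$ be $c_e$ minus the estimate
of $y_v-y_u$ returned at that scale. The arc \emph{passes} if
\begin{equation}\label{eq:test}
 \hat r_e\ge\sigma(e)/16-3\theta_e,
\end{equation}
and \emph{fails} otherwise. Blank slots and arcs of $H$ pass. The test
takes time $n^{o(1)}$ and can be evaluated in superposition.

\paragraph{The procedure.}
Start the phase with no probes and with an exact optimum $f$ of
$(H,c+\theta)$. Settle, and put a pointer at the start of every array.
While some pointer has not reached the end of its array, use quantum search
to advance it past the next failing slot, or to the end. For each failing
arc $e$ found, perform the following \emph{round}, whose scale is
$\sigma=\sigma(e)$.
\begin{enumerate}
\item Add $e$ to $H$ with flow zero. If $\sigma/2\ge\theta_e$, give it a
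probe of scale $\sigma/2$.
\item Settle.
\item Give each structure its events from this round as one batch. If a
structure of class $j$ flags $v$, return the pointer of the class-$j$ array
of $v$ to its start.
\end{enumerate}
By the minimality of $\sigma(e)$, every probe is inserted on a pair that is
uncovered in its own structure.

\subsection{The length of a phase}

\begin{lemma}\label{lem:consistent}
At a stationary state, let $y$ satisfy~\eqref{eq:stationary}. If a
structure of scale $\sigma$ has no spent live probe, then $y$ is consistent
with the present readings of its probes. If these are also the probes and
readings the structure held after its last batch, each of its estimates has
error at most $\sigma/16$ for $y$. The estimates at scale $\sigma_{\max}$
always satisfy this bound.
\end{lemma}

\begin{proof}
For an unspent probe, $a_e\le\mu'_j/\bar f_e\le\sigma/A^2$ and
$a'_e\le2\mu'_j/w_e\le\theta_e/A$. Since $\theta_e,p_e\le\sigma$, we have
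$\ell_e\le3\sigma$. Equation~\eqref{eq:stationary} gives
\[
 |y_v-y_u-\rho_e|\le a_e+a'_e+|p_e-\hat p_e|+\ell_e/A\le6\sigma/A=\beta.
\]
Lemma~\ref{lem:est}(a) bounds the error by $66h\sigma/A\le\sigma/16$. The
artificial arcs give $|y_v-y_1|\le\|c\|_\infty+2(\Delta_0+2\Gamma)\le5\Gamma$
for all $v$, which handles $\sigma_{\max}$.
\end{proof}

In particular, a consistent potential exists after each batch, as
Section~\ref{sec:est} requires.

\begin{lemma}\label{lem:rounds}
The number of completed rounds that add an arc of class $j$ is at most $A$
times the number of moves and fills in class $j$.
\end{lemma}

\begin{proof}
Consider only class $j$. We claim that a round of scale $\sigma$ contains a
move, a fill, or the retirement of a probe of scale $\sigma$. Suppose not.
Let $e$ be the added arc, and take $y$ at the first stationary state of the
round. The scale-$\sigma$ probes are unchanged and none is spent.
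Lemma~\ref{lem:consistent} and the failure of~\eqref{eq:test} give
\begin{equation}\label{eq:low}
 r_e(y)<\sigma/8-3\theta_e.
\end{equation}
Since $e$ has not filled, $a'_e\le\theta_e/A$, and~\eqref{eq:stationary}
gives $r_e(y)\ge-2\theta_e+(1-1/A)p_e$. If $e$ has a probe, it has not
moved, so $p_e\ge(1-1/A)\sigma/2$. If $e$ has no probe, then
$\sigma<2\theta_e$. Both cases contradict~\eqref{eq:low}.

Let $I_\sigma$ count the completed rounds of scale $\sigma$, and let
$G_\sigma$ count those among them that contain a move or fill. A probe of
scale $\sigma$ is created in a round of scale $2\sigma$ and retires at most
once. Hence $I_\sigma\le G_\sigma+I_{2\sigma}$, where
$I_{2\sigma_{\max}}=0$. Each $I_\sigma$ is therefore at most the total
number of moves and fills. There are at most $A$ scales.
\end{proof}

\begin{lemma}\label{lem:phase}
Suppose this phase and all earlier ones start with~\eqref{eq:invariant}.
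Then the phase has at most $n^{o(1)}\max_jK_j$ steps, and at most
$n^{o(1)}K_j$ rounds and events in class $j$. Throughout the phase,
$\mathcal W=O(\Delta/A^2)$.
\end{lemma}

\begin{proof}
Let $X$ be $z$ times the number of steps so far that changed $f$. It bounds
the sum of $\ell_e|\chi_e|$ over all these steps and all arcs. We prove
that $X\le4A^2\Delta$, assuming the corresponding bound for earlier phases.
Consider any moment up to and including a first violation, so that
$X\le5A^2\Delta$.

\emph{Decrease.}
Along a step, $\ell_e|f_e-\bar f_e|\le2z\le\mu'_j/(4A^2)$.
By~\eqref{eq:phi}, the true slope of each $\psi$ term is within a factor
$1\pm1/(2A^2)$ of its recorded slope. So $\partial\Phi/\partial f_e$ is
within $\ell_e/(2A^2)$ of $g_e$. Since $g^\top\chi=-z/A^2$, the steps have
lowered $\Phi$ by at least $X/(2A^2)$. Adding an arc at flow zero does not
raise $\Phi$. Initially $\Phi\le\OPT+\Delta$, since $f$ is feasible.

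\emph{Counting.}
Between consecutive refreshes, \eqref{eq:phi} shows that $p_e$ changes by
at most $\sigma_e\ell_e/\mu_j$ times the change in $\bar f_e$. Each move
therefore accounts for at least $\mu_j/A$ of $X$. Each fill accounts for at
least $\theta_ew_e/2\ge M_j/4$. Put $N_j=\Delta/\mu_j=A^7RK_j$, which is
the same in all phases. Class $j$ has had $O(A^3N_j)$ moves and
$O(N_j/A^3)$ fills. By Lemma~\ref{lem:rounds}, it has had $O(A^4N_j)$
rounds and events. Over all phases so far, $H$ has acquired $O(A^5N_j)$
arcs of class $j$.

Apply Lemma~\ref{lem:est}(c) at each scale after the last completed round.
A round in progress adds at most one probe. So the number of live probes of
class $j$ is at most
\[
 1+2ARK_j+O(A^4N_j)/A^7=O(N_j/A^3).
\]
Class $j$ contributes $O(\mu'_jA^5N_j+\mu_jN_j/A^3)=O(\Delta/A^3)$ to
$\mathcal W$. Hence $\mathcal W=O(\Delta/A^2)$.

\emph{Range of $\Phi$.}
We have $|f_e|\le w_e+X/\theta_e\le n^{O(1)}$, so every logarithm in $\Phi$
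is at most $A$. By~\eqref{eq:penalty},
\[
 \Phi\ge(c+\theta)^\top f+\Gamma\viol(f)-A\mathcal W
 \ge\OPT-O(\Delta/A).
\]
Retiring a probe whose arc has filled raises $\Phi$ by at most $A\mu_j$.
Any other retiring probe has $\ell_e\ge p_e\ge\sigma_e/2$, so it raises
$\Phi$ by at most $\sigma_e(f_e)_+\le\mu_j/A^6+2z\le2\mu_j/A^6$. By the
counts above, retirements contribute $O(\Delta/A^2)$ per class and
$O(\Delta/A)$ in all.

It follows that $X/(2A^2)\le\Delta+O(\Delta/A)$, and so
$X\le3A^2\Delta$. No violation occurs. All the counts thus hold throughout
the phase, which terminates. The number of steps that change $f$ is at most
$3A^2\Delta/z=n^{o(1)}\max_jK_j$. Apart from the first, each step that
returns a certificate can be charged to a round or a retirement.
\end{proof}

\subsection{Correctness and running time}

\begin{lemma}\label{lem:gap}
At the end of a phase, $\OPT(H,c+\theta/2)\le\OPT+\Delta/2$.
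\end{lemma}

\begin{proof}
Take $y$ at the final stationary state. Let $e\notin H$, and consider the
last time a pointer passed it. Neither end has since been flagged in its
class, so the estimate used then is still held. Lemma~\ref{lem:consistent}
and~\eqref{eq:test} give $r_e(y)\ge-3\theta_e$. As $f_e=0$, we obtain
$r_e(y)(f_e-f^*_e)\le3\theta_ef^*_e$.

For $e\in H$, use~\eqref{eq:stationary} and replace the recorded slopes by
the true ones. There are $t_1,\ldots,t_4\in[3/4,5/4]$ with
\[
 r_e(y)=-t_1\theta_e+t_2\phi_{\mu'_j,\Gamma}(f_e)
 -t_3\phi_{\mu'_j,\Gamma}(w_e-f_e)+t_4\phi_{\mu_j,\sigma_e}(f_e),
\]
where the last term is present only for a live probe. Let $\mathcal W_e$ be
the weight of the $\psi$ terms of $e$. Multiply by $f_e-f_e^*$ and
apply~\eqref{eq:phi}. Using
$-t_1\theta_ef_e\le-\theta_ef_e/2+\theta_e\viol_e(f)$ and
$\theta_e\le\Gamma/4$, we get
\[
 r_e(y)(f_e-f^*_e)\le-\tfrac12\theta_ef_e-\tfrac\Gamma2\viol_e(f)
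 +\tfrac54\theta_ef^*_e+\tfrac54\mathcal W_e.
\]
Sum over all arcs. Equations~\eqref{eq:reduced} and~\eqref{eq:toll} and
Lemma~\ref{lem:phase} give
\[
 (c+\theta/2)^\top f+\tfrac\Gamma2\viol(f)
 \le\OPT+3\theta^\top f^*+\tfrac54\mathcal W\le\OPT+\Delta/2.
\]
Now apply~\eqref{eq:penalty}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
Halving $\Delta$ halves every toll, so Lemma~\ref{lem:gap}
maintains~\eqref{eq:invariant}. After the last phase,
$\OPT(H,c)\le\OPT+1/2$. Both values are integers, so they are equal. Solve
the explicit instance $H$ and output its optimum.

There are $O(\log n)$ phases. By Lemmas~\ref{lem:est}(b)
and~\ref{lem:phase} and Fact~\ref{fact:cycle}, all classical work takes
time $n^{o(1)}\sum_jK_j$. In one phase, the flags of class $j$ have total
weight $n^{o(1)}K_j$. A flag at $v$ moves a pointer back by at most
$d_j(v)\le\omega_vm_j/K_j$ slots. Thus the class-$j$ pointers pass
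$n^{o(1)}m_j$ slots in total. The number of searches is at most $n$ plus
the number of flags and rounds, which is $n^{o(1)}K_j$. The searches
therefore take time $n^{o(1)}(K_j+\sqrt{m_jK_j})$.

To obtain the potential, take the residual network of the output flow. It
has no negative cycle, and its arrays are simulated by lookups in the
stored flow. Add a root with zero-cost arcs to all vertices, send one unit
to each vertex, and give all arcs capacity $n+1$. A shortest-path tree is
optimal, with or without the capacities, and uses $n$ arcs. Run the
algorithm above with one class and budget $n+1$. The support of the
returned flow reaches all vertices from the root, and all its arcs are
tight for the distances. A traversal of the support gives the distances.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mcf}]
The first statement is Theorem~\ref{thm:classes} with one class; we may
assume $K\le n+m$. In the standard circulation for bipartite matching, a
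matching uses $O(n)$ arcs. An uncapacitated instance has an optimum
supported on a forest, and capacities $\|b\|_1+1$ preserve it. For vertex
capacities, with $s,t$ nonadjacent, split each other vertex into an arc and
add a return arc of cost $-1$. Give the original arcs capacities too large
to be attained. In a basic optimum, the arcs strictly between their bounds
form a forest, and only $O(n)$ arcs can be saturated. So $K=O(n)$ in every
case. A minimum cut is found by reachability in the residual network. A
matrix simulates arrays of total length $O(n^2)$.
\end{proof}

\section{Maximum flow and minimum cut}\label{sec:flow}

We now prove Theorem~\ref{thm:flow}. Every call to
Theorem~\ref{thm:classes} is stopped when it reaches its time bound, so
that bound also holds when the hypotheses fail. Dyadic costs and demands
are scaled to integers.

\subsection{Vertex orders and dual potentials}

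Consider a directed network given by its matrix, with maximum flow value
$\nu$. An \emph{order} is a bijection $\pi:V\to[n]$. A nonempty list $\Pi$
of orders defines the costs
\[
 c_{(u,v)}=\min_{\pi\in\Pi}|\pi(u)-\pi(v)|\in[1,n].
\]
For $0<x\le\nu$, let $\Lambda_\Pi(x)\le n^2x$ be the minimum cost of an
$s$--$t$ flow of value $x$. Extending $\Pi$ never increases it. By
duality, $\Lambda_\Pi(x)=\max_y\mathcal D_x(y)$, where
\[
 \mathcal D_x(y)=x(y_t-y_s)-\sum_ew_e\eta_e(y),\qquad
 \eta_{(u,v)}(y)=(y_v-y_u-c_{(u,v)})_+.
\]

\begin{lemma}\label{lem:order}
Let $y$ be any potential. Obtain $\Pi'$ from $\Pi$ by appending an order
that sorts the vertices by $y$. Then, with $\mathcal D_x$ defined by $\Pi$,
\[
 \Lambda_{\Pi'}(x)\le\Lambda_\Pi(x)-\mathcal D_x(y)+2nx.
\]
\end{lemma}

\begin{proof}
We may assume $y_s<y_t$, since otherwise $\mathcal D_x(y)\le0$. Decompose
an optimal flow for $\Pi$ into $s$--$t$ paths. For one path $P$, the
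intervals $[y_u,y_v]$ of its arcs with $y_u<y_v$ cover $[y_s,y_t]$. Let
$P'\subseteq P$ give a minimal subcover. Its old cost is at least
$y_t-y_s-\sum_{e\in P}\eta_e(y)$.

List the intervals of $P'$ from left to right. By minimality, those in odd
positions are pairwise disjoint, and so are those in even positions. The
corresponding intervals of the new order are disjoint as well. Hence the
new cost of $P'$ is at most $2n$. No other arc becomes more expensive.
Summing over the paths and using $f_e\le w_e$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:dual}
There is a power of two $C=O(\log n)$ with the following property. Given
$\Pi$ with $|\Pi|=n^{o(1)}$ and a power of two $x\in[1/n,\nu]$, one can
compute in time $n^{3/2+o(1)}$ a potential $y$ that satisfies
$\mathcal D_x(y)\ge\Lambda_\Pi(x/C)$ with probability at least $1/3$.
\end{lemma}

\begin{proof}
Choose $J=O(\log n)$ with $2^J\ge\sum_ew_e$, a power of two
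$C\in[8(J+1),16(J+1))$, and $B=\lceil n\log^2n\rceil$. For each arc $e$
and $0\le i\le J$, independently create a copy $(e,i)$ with probability
$\min\{1,w_e2^{-i}\}$ and capacity $4\max\{w_e,2^i\}$. Let $W_{e,i}$ be
this capacity, or zero if the copy is absent. Then $\mathbb EW_{e,i}=4w_e$.
Every copy $(e,0)$ is present, so the sampled network carries a flow of
value $x$. A random string gives access to it through arrays of total
length $O(n^2\log n)$.

For a power of two $\lambda\in[x/n^2,2n^2x]$, give $(e,i)$ the cost
$c_e+\lambda2^{-i}$. Let $S(\lambda)$ be the minimum cost of a flow of
value $x$ in the sampled network. Cost times capacity is at least $\lambda$
on each copy, so an optimal flow has load at most $S(\lambda)/\lambda$. An
optimal potential satisfies
\begin{equation}\label{eq:sampled}
 S(\lambda)=x(y_t-y_s)-\sum_{e,i}W_{e,i}\bigl(\eta_e(y)-\lambda2^{-i}\bigr)_+.
\end{equation}
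For all samples and all such $\lambda$, the optimal potentials given by
distances lie in one fixed grid $\mathcal Y$ of size $n^{O(n)}$.

We claim that, with high probability, all $y\in\mathcal Y$ and all
$\lambda$ satisfy
\begin{equation}\label{eq:uniform}
 \sum_{e,i}W_{e,i}\bigl(\eta_e(y)-\lambda2^{-i}\bigr)_+
 \ge\sum_ew_e\eta_e(y)-B\lambda/2.
\end{equation}
Fix $y$ and $\lambda$. Arcs with $\eta_e<2\lambda2^{-J}$ contribute at most
$2\lambda$ to the sum on the right. For each other arc, take the least $i$
with $\eta_e\ge2\lambda2^{-i}$ and put $Y_e=W_{e,i}\eta_e/2$. The left side
is at least $\sum_eY_e$, and $\mathbb EY_e=2w_e\eta_e$. Either $Y_e$ is
deterministic, or $w_e<2^i$. In the latter case $i\ge1$ and
$\eta_e<4\lambda2^{-i}$, so $Y_e\le8\lambda$. In both cases
$\mathbb E\exp(-Y_e/(8\lambda))\le\exp(-w_e\eta_e/(8\lambda))$, using
$e^{-a}\le1-a/2$ on $[0,1]$. By independence and Markov's inequality,
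summing over these arcs,
\[
 \Pr\Bigl[\sum Y_e\le\sum w_e\eta_e-B\lambda/4\Bigr]\le e^{-B/32}.
\]
A union bound proves~\eqref{eq:uniform}. Together with~\eqref{eq:sampled},
it shows that an optimal potential $y\in\mathcal Y$ satisfies
\begin{equation}\label{eq:transfer}
 \mathcal D_x(y)\ge S(\lambda)-B\lambda/2.
\end{equation}

Start with $\lambda\in[n^2x,2n^2x)$. Since $\mathcal D_x(y)\le n^2x$,
\eqref{eq:transfer} gives $S(\lambda)\le B\lambda$. Repeatedly halve
$\lambda$ and solve the sampled instance by Theorem~\ref{thm:classes}, with
one class and budget $2B$. Stop as soon as $S(\lambda)>B\lambda$. The
budget is valid because $S(\lambda)\le S(2\lambda)\le2B\lambda$. Since
$S(\lambda)\ge x$, we stop with $\lambda\ge x/(2B)\ge x/n^2$. Output the
last potential, for which $\mathcal D_x(y)\ge S(\lambda)/2$. There are
$O(\log n)$ calls, each taking time $n^{3/2+o(1)}$.

Finally, fix a maximizer $y^*$ of $\mathcal D_{x/C}$. By Markov's
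inequality, with probability at least $1/2$ we have
$\sum_{e,i}W_{e,i}\eta_e(y^*)\le C\sum_ew_e\eta_e(y^*)$. Weak duality then
gives $S(\lambda)\ge C\Lambda_\Pi(x/C)$ for every $\lambda$. This proves
the lemma, once the random string is simulated as in
Section~\ref{sec:model}.
\end{proof}

\subsection{Directed networks}

\begin{proof}[Proof of Theorem~\ref{thm:flow}(i)]
Put $L=\lceil\sqrt{\log_2n}\rceil$ and $k=2^L$. Then $k^L\ge n$, and $k$
and $C^L$ are $n^{o(1)}$. For a power of two $x$ with $1\le x\le\nu$, we
first find an integral flow of value $x'=\max\{1,x/C^L\}$ in time
$n^{1+o(1)}\sqrt{n+x}$.

Start with one arbitrary order, and put $x_i=x/C^i$. In stage
$i=0,\ldots,L-1$, run Lemma~\ref{lem:dual} with value $x_i$ a total of
$O(k\log n)$ times, appending the order of the output after each run. With
high probability at least $k$ runs succeed. Let $\Pi_i$ be the list at the
start of stage $i$. Summing Lemma~\ref{lem:order} over $k$ successful runs
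gives
\[
 0\le\Lambda_{\Pi_i}(x_i)-k\Lambda_{\Pi_{i+1}}(x_{i+1})+2knx.
\]
Thus the final list $\Pi=\Pi_L$ has $|\Pi|=n^{o(1)}$ and
$\Lambda_\Pi(x_L)\le n^2x/k^L+4nx\le5nx$. Capacities are at least one, so
$\Lambda_\Pi$ is linear on $[0,1]$. It follows that
$\Lambda_\Pi(x')\le5C^Lnx$.

For each power of two $q\le n$, let class $q$ consist of the arcs with cost
in $[q,2q)$. Its array at $v$ has slots for both directions of each pair
within distance $2q$ of $v$ in an order of $\Pi$. A slot is blank unless it
gives an arc of that class. The total length is $m_q=O(nq|\Pi|)$. An
integral optimal flow of value $x'$ uses at most $5C^Lnx/q$ arcs of class
$q$. Apply Theorem~\ref{thm:classes} with
\[
 K_q=n+\min\{m_q,\,5C^Lnx/q\}.
\]
The factors $q$ cancel in the product of the array length and the arc
count, so $K_q+\sqrt{m_qK_q}\le n^{1+o(1)}\sqrt{n+x}$, as required.

Now try $x=1,2,4,\ldots$ with these time limits. Check that each output is
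a feasible flow of value $x'$, and stop at the first failure. Every
$x\le\nu$ succeeds, and a success implies $x\le C^L\nu$. If $\nu\ge1$, the
last success has value at least $\nu/(2C^L)$ and is found in time
$n^{1+o(1)}\sqrt{n+\nu}$. Augment by this flow and repeat in the residual
network, whose matrix is simulated from the input and the stored flow.
After $O(C^L\log n)$ augmentations the residual flow value is zero, which
is detected by a failure at $x=1$. The vertices then reachable from $s$
form a minimum cut.
\end{proof}

\subsection{Undirected networks in adjacency arrays}

An unsorted array gives no access to the pairs that are close in an order.
For undirected graphs we can group edges by degree instead, as
in~\cite{LRL26}, here using the larger degree of the two ends.

\begin{lemma}\label{lem:degrees}
In an undirected network without parallel edges, let $f$ be an integral
maximum flow that minimizes the total flow on edges. Let $d(v)$ be the
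number of edges at $v$, and let $z_v$ be the number of them that $f$ uses.
Then $\sum_vd(v)z_v\le28n\nu$.
\end{lemma}

\begin{proof}
Replace each edge by two opposite arcs of cost one, and take an integral
optimal potential $y$. Call its level sets \emph{layers}. An arc carrying
flow goes to a strictly higher layer. An edge whose ends differ by at least
two in $y$ is saturated, and hence is used. The flow splits into $\nu$
unit paths that each meet a layer at most once. So the numbers $z_v$ sum to
at most $2\nu$ on each layer.

If at least half the neighbors of $v$ are in its own layer or the two
adjacent ones, then $d(v)$ is at most twice the total size of these three
layers. Such vertices contribute at most $12n\nu$.

Every other vertex has $d(v)\le2z_v$. Order the vertices by $y$, and call
the distance between the ends of an edge in this order its span. The spans
along one path sum to at most $n$, so those of all used edges sum to at
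most $n\nu$. The used edges at $v$ have distinct other ends, so their spans
sum to at least $z_v^2/4$. Hence $\sum_vz_v^2\le8n\nu$, and the remaining
vertices contribute at most $16n\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}(ii)]
Use the unit-cost arcs above. Add a return arc $(t,s)$ of cost $-n$ and
large capacity, in a class of its own. The optimal circulations are the
maximum flows of least total flow. For a power of two $q$, let class $q$
contain the edges whose larger end degree lies in $[q,2q)$. Both ends have
degree less than $2q$. So the input arrays of those vertices, with other
edges blanked, give arrays for the class of total length
$m_q=O(\min\{m,nq\})$.

If $F\ge\nu$, Lemma~\ref{lem:degrees} shows that
$K_q=n+\min\{m_q,28nF/q\}$ is a valid budget.
Theorem~\ref{thm:classes} then takes time
$n^{o(1)}(n+\sqrt{mn}+n\sqrt F)$. Try $F=1,2,4,\ldots$ until the output is
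a feasible flow whose residual network has no $s$--$t$ path. The
reachability test also returns a minimum cut.
\end{proof}

\section{Matching lower bounds}\label{sec:lower}

For unit capacities, $\Omega(n^{3/2})$ queries are needed to find the
maximum flow value. This is~\cite[Theorem 1.1]{LRL26}, with one demand
pair, for undirected adjacency arrays. For directed matrices it follows
from the lower bound for bipartite perfect matching~\cite{Zhang04}. The
dependence on the flow value and on the density is also necessary.

\begin{proposition}\label{prop:lower}
Let $n$ be sufficiently large.
\begin{enumerate}
\item[(i)] For an integer $F$ with $n\le F\le n^2/16$, computing the
maximum flow value under the promise $\nu\le F$ requires
$\Omega(n\sqrt F)$ quantum matrix queries.
\item[(ii)] For $n\le m\le n^2/8$, computing the maximum weight of a
matching in a bipartite graph with $\Theta(m)$ edges and weights in
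$\{0,1\}$ requires $\Omega(\sqrt{mn})$ quantum array queries.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the following case of the adversary bound~\cite{Amb02}. Suppose two
nonempty sets of bit strings must be distinguished. If each string of the
first is at Hamming distance one from at least $a$ strings of the second,
and each string of the second from at least $a'$ of the first, then
$\Omega(\sqrt{aa'})$ queries are needed.

For (i), take two sets of $q=\lfloor(n-2)/2\rfloor$ vertices. Join $s$ to
the first set and the second set to $t$, with capacity $q$. Let $q^2$
hidden bits specify unit arcs between the sets. The flow value is the
Hamming weight. For weights $F-1$ and $F$ we have
$a=q^2-F+1=\Omega(n^2)$ and $a'=F$.

For (ii), fix a known $d$-regular bipartite graph with
$q=4\lfloor n/8\rfloor$ vertices per side and $d=\lfloor m/q\rfloor$. The
hidden bits are the weights. Promise that the edges of weight one form a
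matching of size $q/4$ or $q/4+1$. A matching of size $q/4$ is
vertex-disjoint from at least $qd/2$ edges. So $a\ge qd/2$ and $a'=q/4+1$.
\end{proof}

\section{Consequences and further questions}\label{sec:discussion}

On dense graphs, the quantum time complexities of unit-capacity maximum
flow, minimum $s$--$t$ cut, bipartite matching and assignment all have
exponent $3/2$. This is also the exponent for connectivity in the matrix
model~\cite{DHHM06}. The algorithm of Section~\ref{sec:mcf} is classical
and deterministic except for one operation, which finds the next slot of
an array that fails a simple test. It may therefore be useful for other
implicitly given networks where this operation is fast.

Three questions remain. First, the factors $n^{o(1)}$ come both from the
cited data structures and from the levels of Lemma~\ref{lem:est}; we do not
know whether they can be made polylogarithmic. Second, the complexity of
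minimum $s$--$t$ cut in unsorted arrays is still open for sparse undirected
graphs and for directed graphs. Third, our certificates concern differences
of two vertex potentials. An extension to nonbipartite matching would need
comparable certificates for odd-set constraints.

\end{document}
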